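# The capacities of the broadcast, interference and relay channels are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choudhuri, Kim and Mitra found single-letter formulas for causal state communication and recorded the belief that a known formula solves the noncausal case. We refute that formula with a five-state channel and show that no computable formula can replace it. The same obstruction applies to three classical problems of network information theory. No algorithm can approximate, to within any fixed number of bits, the sum capacity of a two-receiver broadcast channel, the sum capacity of a two-user interference channel, or the capacity of a relay channel. All channels are finite and memoryless. The proof rests on a new entropy inequality and on the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky and Vidick.

## 1. Introduction

In state communication [1], an encoder sends a message over a channel with i.i.d. state $S$, and the decoder must also estimate the state within distortion $D$. The paper [1] solves the causal cases. It closes with the noncausal case and the belief that Sutivong's bound

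$$C_{\rm NC}(D)\ \ge\ \max\,[\,I(U;Y)-I(U;S)\,] \tag{1}$$

is tight. The maximum is over $p(u|s)$, $x(u,s)$ and $\hat s(u,y)$ with $\mathbb E\,d(S,\hat S)\le D$.

This is one instance of a basic question: does the capacity of a memoryless system have a computable, single-letter description [2]? The best-known instances are the broadcast, interference and relay channels, all open since the 1970s [3].

**Previous results.** Particular formulas have been refuted. Nair, Xia and Yazdanpanah [4] showed that the Han–Kobayashi region is not optimal. Huang, Liu and Liu [5] recently did the same for Marton's region, by a computer-certified example. A proposed relay formula is refuted in [6]. These results leave open the existence of a better formula.

Impossibility results were known in other models. Capacity is uncomputable for channels with memory [7], and exact solvability of network coding on arbitrary networks is undecidable [8]. Agarwal [9] asked about memoryless networks and noted that even the broadcast case was open. Li [10] described the broadcast capacity region by a first-order formula without cardinality bounds, which does not give an algorithm. To my knowledge, no uncomputability result was known for any of the four problems treated here.

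**New results.** Channels are finite and memoryless, with rational transition probabilities and no feedback. Capacity is defined by vanishing average error. Logarithms are binary, and $h$ is the binary entropy function. As in [1], $D^*$ is the minimum achievable distortion, and $C_{\rm NC}(D)=0$ for $D<D^*$.

**Theorem 1.** *Let $C$ denote any one of the following:*

- *(a) the sum capacity of a deterministic, one-sided, two-user interference channel;*
- *(b) the private-message sum capacity of a two-receiver broadcast channel;*
- *(c) the capacity of a relay channel with a separate noiseless relay-to-destination link.*

*From a Turing machine $\mathsf M$ and an integer $K\ge10$ one can compute a channel and an integer $C_0$ such that*

$$\mathsf M\text{ halts}\ \Rightarrow\ C\ge C_0+K,\qquad\qquad \mathsf M\text{ does not halt}\ \Rightarrow\ C\le C_0+4 .$$

*(d) One can also compute a finite list of noncausal state communication problems with the following property. If $\mathsf M$ halts, then $C_{\rm NC}(0)\ge K-9$ for one of them. Otherwise $D^*\ge1$ for all of them.*

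**Corollary 2.** *Let $C$ be one of these three capacities or $C_{\rm NC}(0)$. Let $f$ be a real function of the channel for which an algorithm can list rationals decreasing to $f$. Then $|f-C|$ is unbounded.*

*Proof.* Suppose $|f-C|\le c$ for an integer $c$, and take $K=2c+11$. Then $\mathsf M$ does not halt if and only if $f<C_0+c+5$. In case (d), the condition is that $f<c+1$ on the whole list. Non-halting would therefore be recursively enumerable, which is false. ∎

A single-letter formula maximizes a continuous function of entropies, under non-strict entropy constraints, over auxiliary variables with computable cardinality bounds. Grid search approximates such a maximum from above. So **none of the four problems has a single-letter characterization in this sense, even up to a constant number of bits.** The same holds for $k$-letter formulas, with $k$ any computable function of the channel. Every computable inner bound and every computable outer bound is arbitrarily far from capacity on some channels.

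The proof uses one deep external result, stated as Theorem 12 in Section 5. Everything else uses only standard tools.

## 2. Pairings

### 2.1 A small counterexample

We use Ahlswede's covering lemma [11]. If $\mathcal Z$ is a nonempty subset of a type class $\mathcal T$ of length $n$, then $O(n)|\mathcal T|/|\mathcal Z|$ coordinate-permuted copies of $\mathcal Z$ cover $\mathcal T$. (Choose the permutations at random.)

**Proposition 3.** *The bound (1) is not tight.*

*Proof.* With probability $1/2$ the state is $*$ ("good"). Otherwise it is uniform on $\mathbb Z_4$ ("faulty"). The input is $(x,x_0)\in\mathbb Z_4\times\{0,1\}$ and the output is $Y=(A,x_0)$. Here $A=x$ if $S=*$, and $A$ is uniform noise otherwise. For $\hat s\in\mathbb Z_4$, let $d(s,\hat s)=\mathbf 1\{s\ne *,\ \hat s\ne s\}$.

We have $I(U,S;Y)\le3-1=H(S)$, so

$$I(U;Y)-I(U;S)=I(U,S;Y)-I(S;U,Y)\le H(S|U,Y).$$

At zero distortion, $(U,Y)$ and $\mathbf 1\{S=*\}$ determine $S$. The event $\{A=x(U,*)\}$ is determined by $(U,Y)$. It has probability $1$ in the good state and $1/4$ otherwise. Hence the right side of (1) at $D=0$ is at most $\frac58h(\frac15)<0.452$.

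Now match the $n$ positions in pairs, each with one good and one faulty position. Send the state of each faulty position through its partner. The decoder estimates each state by the symbol received at the partner, and need not know which of the two was good.

One perfect matching serves $2^{n/2}$ good/faulty patterns, so $2^{n/2+o(n)}$ matchings cover all balanced patterns. The true pattern differs from a balanced one in $O(\sqrt n)$ places on average. Naming the matching uses half of the noiseless bits $x_0$, so $C_{\rm NC}(0)\ge1/2$. ∎

We will show that for large symbol alphabets such pairings are essentially the only good codes, and that the value of the best pairing is uncomputable.

### 2.2 The two main propositions

A *pattern alphabet* is a nonempty set $\Sigma\subseteq\{\pm1\}^m$ of balanced vectors (coordinate sum zero), called *letters*. A sequence $\sigma\in\Sigma^n$ has $N=nm$ coordinates, called *cells*. Write

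$$G=\{c:\sigma_c=+1\},\qquad F=\{c:\sigma_c=-1\},$$

so that $|G|=|F|=N/2$. We also use $G$ and $F$ for a single letter.

A *pairing* is an involution $\tau$ of the cells, possibly with fixed points. Put

$$e(\sigma,\tau)=\#\{c:\sigma_{\tau c}=\sigma_c\},\qquad \mathcal Z(\tau)=\{\sigma\in\Sigma^n:e(\sigma,\tau)=0\}.$$

- $\Sigma$ is **$\theta$-rich** if $|\mathcal Z(\tau)|\ge2^{n\theta}$ for some $n$ and $\tau$.
- $\Sigma$ is **$(\theta,\eta)$-poor** if $H(\sigma|\tau)\le n\theta$ for every $n$ and every random pair $(\sigma,\tau)$ with $\mathbb E\,e(\sigma,\tau)\le\eta N$.

**Proposition 4.** *From $\mathsf M$ and $K$ one can compute $\Sigma$, an integer $\theta\ge0$ and a rational $\eta>0$ such that $\Sigma$ is $(\theta+K)$-rich if $\mathsf M$ halts, and $(\theta,\eta)$-poor otherwise.*

**Proposition 5.** *From $m$ and $\eta$ one can compute a power of two $q$ with the following property. If $\Sigma$ is $(\theta,\eta)$-poor and $\theta\ge0$, then for every $n$ and all jointly distributed $\sigma\in\Sigma^n$ and $A,B\in\mathbb Z_q^N$,*

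$$H(A)+H(\sigma|A,B)-H(A_G|B_F,\sigma)\ \le\ N\log q+n(\theta+1). \tag{2}$$

To see why pairings matter in (2), take $A$ uniform, $B_c=A_{\tau c}$, and $\sigma$ independent of $A$ and uniform on $\mathcal Z(\tau)$. Then $B_F$ reveals $A_G$, and the left side equals $N\log q+\log|\mathcal Z(\tau)|$.

Section 3 deduces Theorem 1 from these propositions. Sections 4 and 5 prove them.

## 3. The four channels

Fix $\Sigma,\theta,\eta,q$ from Propositions 4 and 5. If $\mathsf M$ halts, fix a pairing $\tau$ witnessing richness. If it does not, (2) holds. Lower-case letters describe one channel use. The symbols $\sigma,A,B,X,T,P$ denote the corresponding blocks.

### 3.1 Interference channel

Sender 1 inputs $(a,b)\in\mathbb Z_q^m\times\mathbb Z_q^m$, and sender 2 inputs $(s,x)\in\Sigma\times\mathbb Z_q^m$. The outputs are

$$y_1=a,\qquad y_2=\big(s,\ (a+x)_G,\ b_F\big).$$

Put $C_0=\frac32m\log q+\theta$.

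*If $\mathsf M$ halts.* Sender 1 uses $A$ as its message and sets $B_c=A_{\tau c}$. Sender 2 uses $\sigma\in\mathcal Z(\tau)$ and $X_G$ as its message. Receiver 2 reads $A_G$ from $B_F$ and subtracts it. The sum rate is at least $C_0+K$.

*Otherwise.* In any code, $(A,B)$ and $(\sigma,X)$ are independent. By Fano's inequality, $nR_1\le H(A)+o(n)$ and

$$nR_2-o(n)\le I(\sigma,X;Y_2)\le H(\sigma)+\tfrac N2\log q-H(A_G|B_F,\sigma).$$

Since $H(\sigma)=H(\sigma|A,B)$, inequality (2) gives $C\le C_0+1$.

### 3.2 Broadcast channel

Let $L=q^{2m}$. The input is $(s,a,b,p_1,p_2)\in\Sigma\times\mathbb Z_q^m\times\mathbb Z_q^m\times\mathbb Z_L^2$. Put $u=(a,b)$ and $v=(s,a_G,b_F)$. Each takes at most $L$ values.

At each use the channel draws fresh, independent, uniformly random functions $J_1,J_2$ from the ranges of $u,v$ to $\mathbb Z_L$. It outputs

$$y_1=\big(a,\ J_1,\ p_1+J_1(u)\big),\qquad y_2=\big(s,\ b_F,\ J_2,\ p_2+J_2(v)\big).$$

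Put $C_0=2\log L+m\log q+\theta$.

*If $\mathsf M$ halts.* Let the first message be $(A,P_1)$ and the second be $(\sigma,P_2)$, with $\sigma\in\mathcal Z(\tau)$. Set $B_c=A_{\tau c}$. Receiver 1 can compute every $u$, and receiver 2 every $v$, so both decode. The sum rate is at least $C_0+K$.

*Otherwise.* The random functions charge each receiver for its uncertainty about $u$ or $v$.

**Lemma 6.** *Let $U_1,\dots,U_n$ take values in a set of size at most $L$. Let $(U^n,P^n)$ be independent of i.i.d. uniformly random functions $J_1,\dots,J_n$ into $\mathbb Z_L$. Put $W_i=P_i+J_i(U_i)$. Then $H(W^n|J^n)\ge H(U^n)-n$.*

*Proof.* Write $P^n$ as a function of $U^n$ and an independent seed. Conditioning on the seed cannot increase the left side, so assume that $P^n$ is a function of $U^n$.

Two sequences at Hamming distance $d$ give the same $W^n$ with probability at most $L^{-d}$. The expected number of sequences consistent with $(W^n,J^n)$ is therefore at most $2^n$. By Jensen's inequality, $H(U^n|W^n,J^n)\le n$, which gives the claim. ∎

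Let $U=(A,B)$ and $V=(\sigma,A_G,B_F)$. Applying Lemma 6 conditionally on each message gives

$$I(M_1;Y_1)\le H(A)+n\log L-H(U|M_1)+n,$$
$$I(M_2;Y_2)\le H(\sigma,B_F)+n\log L-H(V|M_2)+n.$$

The messages are independent, so

$$H(U|M_1)+H(V|M_2)\ge I(U,M_1;V,M_2)\ge I(U;V)=H(\sigma,A_G,B_F)-H(\sigma|A,B).$$

Thus $I(M_1;Y_1)+I(M_2;Y_2)$ is at most $2n\log L+2n$ plus the left side of (2). Hence $C\le C_0+3$.

### 3.3 Noncausal state communication

This problem and the relay channel both use the following consequence of (2).

**Lemma 7.** *Assume (2). Let $O$, $\sigma$, $A$ and $T\in\mathbb Z_q^F$ be random, with $A_F$ uniform given $(O,\sigma,T,A_G)$. Let $B$ be a function of $(O,A)$. Suppose the expected number of letters in which $B_F$ and $T$ differ is at most $n/(m\log q)$. Then*

$$H(\sigma,T|O)\le\tfrac N2\log q+n(\theta+4).$$

*Proof.* By Fano's inequality, $\phi:=H(T|B_F,\sigma)\le\frac32n$. Inequality (2) holds for every joint law, so it also holds conditionally on $O$. With all entropies conditioned on $O$,

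$$\begin{aligned}
H(\sigma,T)+H(A_G|\sigma,T)+\tfrac N2\log q&=H(\sigma,T,A)\\
&\le H(A)+H(\sigma|A,B)+\phi\\
&\le N\log q+n(\theta+1)+H(A_G|B_F,\sigma)+\phi\\
&\le N\log q+n(\theta+1)+H(A_G|\sigma,T)+2\phi .\qquad∎
\end{aligned}$$

Compute a rational $0<\epsilon\le1/4$ such that $m(h(2\epsilon)+2\epsilon\log q)\le1$, and such that laws on $\Sigma$ within $\ell_1$-distance $\epsilon$ have entropies within one bit. Let $p$ range over a finite $\epsilon$-net of rational laws on $\Sigma$. For each $p$, compute an integer $b_0$ with

$$H(p)-\theta-7\le b_0\le H(p)-\theta-5,$$

and discard $p$ if $b_0<0$. The problem attached to $p$ is as follows.

- The state is $(s,t)$, with $s\sim p$ and $t$ uniform on $\mathbb Z_q^F$.
- The input is $(x,x_0)\in\mathbb Z_q^m\times\{0,1\}^{b_0}$.
- The output is $(a,x_0)$, where $a_G=x_G$ and $a_F$ is uniform noise.
- A reconstruction $b\in\mathbb Z_q^m$ has distortion $(m\log q)\,\mathbf 1\{b_F\ne t\}$.

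*If $\mathsf M$ does not halt.* Suppose some code has distortion at most $1$. Lemma 7 with $O=X_0^n$ gives $nH(p)-nb_0\le n(\theta+4)$, contrary to the choice of $b_0$. So $D^*\ge1$.

*If $\mathsf M$ halts.* Consider long concatenations of elements of $\mathcal Z(\tau)$ in which each element occurs equally often. At length $n$ there are at least $2^{n(\theta+K)-o(n)}$ of them. They have a common type $p^*$ and a common error-free pairing. By the covering lemma, a list of $2^{n(H(p^*)-\theta-K)+o(n)}$ pairings contains an error-free pairing for every sequence of type $p^*$.

Take $p$ in the net within $\epsilon$ of $p^*$. With probability tending to one, $\sigma$ differs from a sequence of type $p^*$ in at most $\epsilon n$ letters. The encoder uses the noiseless bits to name a pairing for that sequence, and sends each $T_c$ through the partner of $c$.

At most $2\epsilon N$ cells of $F$ have their partner in $F$. Their positions and values cost at most $n+o(n)$ further noiseless bits. The total is at most $n(b_0+9-K)+o(n)$ bits. In particular $b_0\ge K-9$, so $p$ was not discarded. The remaining bits carry the message, so $C_{\rm NC}(0)\ge K-9$.

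### 3.4 Relay channel

Let $\log L=3m^4(\log2q)^3$. The source inputs $(s,x,p)\in\Sigma\times\mathbb Z_q^m\times\mathbb Z_L^m$. Put $t=x_F$ and $a_G=x_G$, and let $a_F$ be uniform noise. The channel also draws independent uniform keys $E_{c,k}\in\mathbb Z_L$, one for each cell $c$ and each $k\in\mathbb Z_q$. Define

$$\mathcal I=\{(c,k):\ c\in G,\ \text{ or }\ c\in F\text{ and }k=t_c\}.$$

- The relay observes $(a,E)$.
- The destination observes $y=\big(s,\ t,\ a_F,\ (p_c+E_{c,k})_{(c,k)\in\mathcal I}\big)$. It also receives the relay's input, an element of $\mathbb Z_L^m$, without noise.

Put $C_0=m\log L+\frac m2\log q+\theta$. The relay can forward only one key per cell, and to choose a useful key it must estimate $t$.

*If $\mathsf M$ halts.* The message is $(\sigma,T,P)$ with $\sigma\in\mathcal Z(\tau)$. The source sets $X_c=X_{\tau c}=T_c$ for $c\in F$. The relay computes $B_c=A_{\tau c}$, so that $B_F=T$, and sends $(E_{c,B_c})_c$ during the next block.

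The destination knows $A_F$ and obtains $A_G$ from $T$. It therefore knows $B$ and recovers $P$. Using many blocks gives $C\ge C_0+K$.

*Otherwise.* Consider any code with message $M$. Let $W$ be the relay's input sequence, which is a function of $(A,E)$. Since $E$ is independent of $(M,A)$,

$$\Lambda:=H(W|M,Y)=H(W|A,\sigma,T,E_{\mathcal I}).$$

Given $(\sigma,T)$, the rest of $Y$ is uniform and independent of $M$. Therefore

$$I(M;Y,W)\le H(\sigma,T)+N\log L-\Lambda. \tag{3}$$

We may assume $I(M;Y,W)\ge N\log L$, since otherwise the desired bound already holds. Then $\Lambda\le H(\sigma,T)\le N\log2q$.

Using fresh randomness, draw $(\sigma',T')$ from the conditional law of $(\sigma,T)$ given $A$. Let $F'$ and $\mathcal I'$ be the corresponding sets. Put

$$\Omega=(A,\sigma,T,\sigma',T'),\qquad\mathcal C=\{c\in F\cap F':T_c\ne T'_c\}.$$

For $c\in\mathcal C$, the key $E_{c,T_c}$ is not part of $E_{\mathcal I'}$. So, given $\Omega$, the law of $(Y,E_{\mathcal I'})$ depends on $M$ only through $(P_c)_{c\notin\mathcal C}$. Also $(A,\sigma',T',E)$ has the same law as $(A,\sigma,T,E)$. Hence

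$$\begin{aligned}
N\log L\le I(M;Y,W)&\le H(\Omega)+I(M;Y,E_{\mathcal I'}|\Omega)+H(W|\Omega,E_{\mathcal I'})\\
&\le2N\log2q+(N-\mathbb E|\mathcal C|)\log L+\Lambda .
\end{aligned}$$

This gives $\mathbb E|\mathcal C|\le3N\log(2q)/\log L$.

For a cell $c$, put $\pi_k=\Pr(c\in F,\,T_c=k\,|\,A)$, and let $B_c$ be a maximizing $k$. The conditional probability that $c\in F$ and $B_c\ne T_c$ is $\delta_c=\sum_k\pi_k-\max_k\pi_k$. Moreover,

$$\Pr(c\in\mathcal C\,|\,A)=\sum_{k\ne k'}\pi_k\pi_{k'}\ge\delta_c^2 .$$

By Cauchy–Schwarz, the expected number of wrong cells is at most $\sqrt{N\,\mathbb E|\mathcal C|}\le n/(m\log q)$. Lemma 7 with $O$ constant, together with (3) and Fano's inequality, gives $C\le C_0+4$.

This proves Theorem 1, given Propositions 4 and 5.

## 4. Proof of Proposition 5

We first show that all odd overlaps between posterior samples of $\sigma$ are small. We then turn this symmetry into a pairing, using little extra information. No constant below depends on $N$.

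### 4.1 Odd overlaps

For a law $\mu$ on $\{\pm1\}^N$ and odd $k$, define

$$\varepsilon_k(\mu)=\frac1N\max\ \mathbb E\Big|\sum_cs^1_c\cdots s^k_c\Big|,$$

where the maximum is over all couplings of $s^1,\dots,s^k$, each with law $\mu$. Appending two identical samples shows $\varepsilon_k\le\varepsilon_{k+2}$. Mixing couplings shows that $\varepsilon_k$ is concave in $\mu$.

Put $\Delta=N\log q-H(A)+H(A_G|B_F,\sigma)$, and let $\mu_{A,B}$ be the law of $\sigma$ given $(A,B)$.

**Lemma 8.** *If $\Delta\le N$, then $\mathbb E\,\varepsilon_k(\mu_{A,B})\le2k^23^k/\log q$ for every odd $k$.*

*Proof.* For now let $k$ be arbitrary. Take any $\sigma^1,\dots,\sigma^k$ such that each $(\sigma^j,A,B)$ has the law of $(\sigma,A,B)$. Let $G_j,F_j$ be their sets. Write $H_\omega$ for entropy given a value $\omega$ of $(\sigma^1,\dots,\sigma^k)$, and put

$$\gamma=N\log q-H_\omega(A),\qquad\alpha_j=H_\omega(A_{G_j}|B_{F_j}),\qquad\beta=\gamma+\sum_j\alpha_j .$$

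These quantities are nonnegative, and $\mathbb E\beta\le kN+k\Delta\le2kN$. Every set $I$ of cells has $H_\omega(A_I)\ge|I|\log q-\gamma$. Since $|G_j|=|F_j|$, it follows that

$$H_\omega(B_{F_j})\ge|F_j|\log q-\beta,\qquad H_\omega(B_{F_j}|A_{G_j})\le\beta. \tag{4}$$

*Unions.* We have

$$\textstyle|\bigcup G_j|\log q-\gamma\le H_\omega(A_{\cup G_j})\le|\bigcup F_j|\log q+\sum\alpha_j.$$

Taking complements gives $(|\bigcap G_j|-|\bigcap F_j|)\log q\le\beta$.

*Intersections.* Let $W=B_{\cap F_j}$. For any sets $I,I'$ we have the Shannon inequality

$$H_\omega(W|A_{I\cap I'})\le H_\omega(W|A_I)+H_\omega(W|A_{I'})+I_\omega(A_I;A_{I'}|A_{I\cap I'}),$$

whose last term is at most $\gamma$. Induction and (4) give $H_\omega(W|A_{\cap G_j})\le(2k-1)\beta$. Also $H_\omega(W)\ge|\bigcap F_j|\log q-\beta$ by (4). So $(|\bigcap F_j|-|\bigcap G_j|)\log q\le2k\beta$.

Together,

$$\mathbb E\,\Big|\,|\textstyle\bigcap G_j|-|\bigcap F_j|\,\Big|\le4k^2N/\log q. \tag{5}$$

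Now let $k$ be odd. Expand the product using $\sigma^j=2\mathbf 1_{G_j}-1$, expand it again using $-\sigma^j=2\mathbf 1_{F_j}-1$, and subtract:

$$2\sum_c\prod_j\sigma^j_c=\sum_{\emptyset\ne J\subseteq[k]}\pm2^{|J|}\Big(\big|\bigcap_{j\in J}G_j\big|-\big|\bigcap_{j\in J}F_j\big|\Big).$$

Choose an optimal coupling for each value of $(A,B)$, and apply (5) to each $J$. ∎

### 4.2 Stable laws

In this subsection mutual information is in nats. Call a finitely supported random vector $x\in\mathbb R^N$ **$\kappa$-stable** if every $W$ jointly distributed with it satisfies

$$\mathbb E\,\|\mathbb E[x|W]-\mathbb Ex\|^2\le2\kappa\,I(x;W).$$

Stability implies $\operatorname{Cov}(x)\preceq\kappa I$. To see this, let $v$ be a unit eigenvector of the covariance with eigenvalue $\lambda$, and let $\Pr(W=\pm1|x)=\frac12(1\pm t\langle v,x-\mathbb Ex\rangle)$. The left side is $t^2\lambda^2$, while $I(x;W)=t^2\lambda/2+O(t^4)$. Let $t\to0$.

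The next lemma is in the spirit of the measure decompositions of Eldan [12] and of El Alaoui and Montanari [13].

**Lemma 9.** *For every random $s\in\{\pm1\}^N$ and $\kappa>0$ there is a finite-valued $V$ such that $I(s;V)\le N/(2\kappa)$ and every conditional law of $s$ given $V=v$ is $\kappa$-stable.*

*Proof.* Minimize $\mathbb E\operatorname{tr}\operatorname{Cov}(s|V)+2\kappa I(s;V)$ over all $V$. The objective is the average of a continuous function of the posterior law. By compactness and Carathéodory's theorem, a finite-valued $V$ attains the minimum.

Comparison with a constant $V$ gives $2\kappa I(s;V)\le N$. If some conditional law were not stable, refining that value of $V$ by a violating $W$ would lower the objective. ∎

The following argument isolates the first Hermite level, as in Pisier's $K$-convexity estimate [14].

**Lemma 10.** *Let $x,y\in\mathbb R^N$ be centered and $\kappa$-stable, with $\kappa\ge1$ and covariances $C_x,C_y$. Suppose $\mathbb E\langle x,y\rangle\le\epsilon N$ under every coupling, where $0<\epsilon\le1$. Then*

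$$0\le\operatorname{tr}(C_xC_y)\le4\kappa^3\epsilon^{1/4}N .$$

*Proof.* Let $t>0$, and let $Z$ be a standard Gaussian vector independent of $x$. Draw $x'$ from the posterior law of $x$ given $tx+Z$. Then $x'$ has the law of $x$.

The Jacobian of the posterior mean is $t$ times the posterior covariance. Gaussian integration by parts therefore gives

$$\mathbb E[x'Z^{\mathsf T}]=t\bar C_x,\qquad\text{where }\ \bar C_x:=\mathbb E\operatorname{Cov}(x\,|\,tx+Z)\preceq C_x .$$

By stability,

$$\operatorname{tr}(C_x-\bar C_x)\le2\kappa I(x;tx+Z)\le\kappa t^2\,\mathbb E\|x\|^2\le\kappa^2t^2N .$$

Construct $(y',Z')$ and $\bar C_y$ in the same way. Couple $Z$ and $Z'$ with correlation $\rho$ in each coordinate, keeping all other randomness independent.

The functions $\mathbb E[x'|Z]$ and $\mathbb E[y'|Z']$ have mean zero and squared $L^2$ norm at most $\kappa N$. Their linear Hermite parts are $t\bar C_xZ$ and $t\bar C_yZ'$. Hermite level $j$ contributes to their inner product with a factor $\rho^j$, so

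$$\epsilon N\ge\mathbb E\langle x',y'\rangle\ge\rho t^2\operatorname{tr}(\bar C_x\bar C_y)-\rho^2\kappa N .$$

All four covariance matrices are at most $\kappa I$, so

$$\operatorname{tr}(C_xC_y)\le\operatorname{tr}(\bar C_x\bar C_y)+2\kappa^3t^2N.$$

Take $\rho=\epsilon^{1/2}$ and $t^2=\epsilon^{1/4}$. ∎

### 4.3 Finding the pairing

**Lemma 11.** *From rationals $\kappa\ge1$ and $0<\xi\le1/4$ one can compute an odd $k_0$ with the following property. If $s\sim\mu$ is a $\kappa$-stable random balanced vector in $\{\pm1\}^N$ and $\varepsilon_{k_0}(\mu)\le1/k_0$, then some fixed pairing $\tau$ has $\mathbb E\,e(s,\tau)\le5\xi N$.*

*Proof.* Call a quantity *negligible* if, for any prescribed $\zeta>0$, its absolute value is at most $\zeta N$ once $k_0$ exceeds a computable threshold independent of $N$ and $\mu$. The polynomial approximations below are of explicit Lipschitz functions, so they are computable.

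Put $\bar s_c=\mathbb Es_c$ and $w(r)=\max(1-r^2,\xi)^{-1/2}$, and define

$$u_c=w(\bar s_c)(s_c-\bar s_c),\qquad R_{ac}=\mathbb E\,u_au_c .$$

Then $|u_c|\le2/\sqrt\xi$. Also $R_{cc}\le1$, with equality if $1-\bar s_c^2\ge\xi$. The vector $u$ is $\kappa'$-stable with $\kappa'=\kappa/\xi$. Hence $R\preceq\kappa'I$, and

$$\sum_cR_{ac}^2\le\kappa'\quad\text{for every }a. \tag{6}$$

**Step 1: $\sum_{a,c}R_{ac}^k$ is negligible for each odd $k\ge3$.** Let $y$ be the coordinatewise product of independent copies $u^2,\dots,u^k$ of $u$. It is centered, with covariance entries $R_{ac}^{k-1}$.

We check that $y$ is stable. Given $W$, arrange that $(u^2,\dots,u^k)\to y\to W$ is a Markov chain, and put $W'=(W,u^3,\dots,u^k)$. Then $I(u^2;W')\le I(y;W)$. By Jensen's inequality,

$$\mathbb E\|\mathbb E[y|W]\|^2\le(4/\xi)^{k-2}\,\mathbb E\|\mathbb E[u^2|W']\|^2\le2\kappa'(4/\xi)^{k-2}I(y;W).$$

Any coupling of $u$ and $y$ extends to a coupling of $k$ samples $s^j$ from $\mu$, with

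$$\langle u,y\rangle=\sum_cw(\bar s_c)^k\prod_{j=1}^k(s^j_c-\bar s_c).$$

Approximate the even function $w^k$ uniformly by an even polynomial and expand. Up to an arbitrarily small multiple of $N$, we obtain a fixed linear combination of sums $\sum_c\bar s_c^{\,l}\prod_{j\in J}s_c^j$ with $l+|J|$ odd.

Replacing $\bar s_c^{\,l}$ by a product of $l$ fresh independent samples preserves the expectation. Each such expectation is therefore at most $N\varepsilon_{l+|J|}(\mu)\le N/k_0$ in absolute value. So $\mathbb E\langle u,y\rangle$ is negligible, uniformly over couplings. Lemma 10 completes the step.

**Step 2: choosing a scale.** Let $j_0=\lceil20\kappa'^2/\xi\rceil$. Consider the $j_0$ disjoint windows $[1-4\gamma,1-\gamma)$ with $\gamma=\xi4^{-j}$ and $1\le j\le j_0$. All of them lie in $[3/4,1)$.

By (6), each $a$ has at most $2\kappa'$ cells $c$ with $|R_{ac}|\ge3/4$. So some window contains $|R_{ac}|$ for at most $2\kappa'N/j_0$ ordered pairs $(a,c)$. Fix that window and its $\gamma$. Call $a$ *clean* if no $|R_{ac}|$, including $R_{aa}$, lies in the window.

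Let $\psi$ be the odd continuous function that equals $0$ on $[0,1-4\gamma]$, equals $1$ on $[1-\gamma,1]$, and is linear in between. Approximate $\psi(r)/r^2$ uniformly by odd polynomials. By (6) and Step 1, $\sum_{a,c}\psi(R_{ac})$ is negligible. Choose $k_0$ so that this sum is at most $\xi N/2$ for each of the $j_0$ possible windows.

**Step 3: pairing correlated cells.** Let $\mathcal A$ be the set of clean cells with $R_{aa}\ge1-\gamma$. Suppose $a,c$ are clean and $\psi(R_{ac})\ne0$. Then $|R_{ac}|\ge1-\gamma$, so $R_{aa},R_{cc}\ge(1-\gamma)^2$. Cleanness then puts both cells in $\mathcal A$.

For vectors in the unit ball of a Hilbert space, $\langle x,y\rangle\ge1-\gamma$ and $\langle y,z\rangle\ge1-\gamma$ imply

$$\langle x,z\rangle\ge2(1-\gamma)^2-1\ge1-4\gamma.$$

Apply this to the vectors $\pm u_a\in L^2(\mu)$. By cleanness, $|R_{ac}|\ge1-\gamma$ is an equivalence relation on $\mathcal A$. Each class has two sides, of sizes $n^+$ and $n^-$, with $\psi(R_{ac})=1$ within a side and $-1$ across sides.

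The terms involving an unclean cell contribute at most $8\kappa'^2N/j_0$ in absolute value. Therefore

$$\sum_{\rm classes}|n^+-n^-|\le\sum_{\rm classes}(n^+-n^-)^2\le\frac{\xi N}2+\frac{8\kappa'^2N}{j_0}.$$

In each class, pair cells from opposite sides as far as possible. The leftover cells and the unclean cells together number at most $\xi N$.

If $a$ and $c$ are paired, then $s_a$ and $-s_c$ have correlation coefficient at least $1-\gamma$. For positively correlated signs $z,z'$, the squared correlation coefficient is at most $\Pr(z'=1|z=1)\Pr(z'=-1|z=-1)$, hence at most $\Pr(z=z')$. So $\Pr(s_a=s_c)\le2\gamma\le\xi$.

**Step 4: nearly constant cells.** A clean cell outside $\mathcal A$ has $R_{cc}<1$, so $|\bar s_c|>1-\xi$. Pair such cells with means of opposite signs as far as possible. These pairs also err with probability at most $\xi$.

Suppose $r$ such cells remain, all with means of the same sign. We have $\sum_c\bar s_c=0$, and every pair formed contributes at most $2\xi$ in absolute value to this sum. Thus $r(1-\xi)\le2\xi N$, so $r\le3\xi N$.

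Let $\tau$ fix all unpaired cells. Then $\mathbb E\,e(s,\tau)\le\xi N+\xi N+3\xi N$. ∎

### 4.4 Conclusion of the proof

Decreasing $\eta$ preserves the hypothesis, so assume $\eta\le1/m$. Take $k_0$ from Lemma 11 with $\kappa=1/\eta$ and $\xi=\eta/10$. Choose a power of two $q$ with $2k_0^33^{k_0}/\log q\le\eta/2$.

Inequality (2) says that $H(\sigma|A,B)-\Delta\le n(\theta+1)$. This is immediate if $\Delta>N$, so assume $\Delta\le N$.

Apply Lemma 9 to each $\mu_{A,B}$. We obtain $V$ with $I(\sigma;V|A,B)\le\eta N\le n$ bits, such that all posteriors $\mu_{A,B,V}$ are $\kappa$-stable. By concavity, Lemma 8 and Markov's inequality,

$$\Pr\big(\varepsilon_{k_0}(\mu_{A,B,V})>1/k_0\big)\le\eta/2 .$$

Outside this event let $\tau$ be the pairing from Lemma 11, and on it let $\tau$ be the identity. Then $\tau$ is a function of $(A,B,V)$, and $\mathbb E\,e(\sigma,\tau)\le\eta N$. Since $\Sigma$ is poor,

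$$H(\sigma|A,B)\le H(\sigma|\tau)+I(\sigma;V|A,B)\le n\theta+n .\qquad∎$$

## 5. Proof of Proposition 4

Let $\Gamma$ be the free group on $g\ge1$ generators. Let $\mathcal B$ be its ball of radius $r\ge1$, and let $\mathcal P$ be a family of subsets of $\mathcal B$. When $\Gamma$ acts on a nonempty finite set, say that a point $i$ *passes* if $\{w\in\mathcal B:wi=i\}\in\mathcal P$.

**Theorem 12** (Bowen–Chapman–Lubotzky–Vidick [15]; Bowen–Chapman–Vidick [16]). *From a Turing machine $\mathsf M$ one can compute $g,r,\mathcal P$ and a rational $\lambda>0$ with the following property. If $\mathsf M$ halts, there is a finite action in which every point passes. Otherwise, in every finite action at least a fraction $\lambda$ of the points fail.*

This is [16, Theorem 1.1] combined with the reduction from games to subgroup tests in [15]. It builds on $\mathsf{MIP}^*=\mathsf{RE}$ [17]. A test in [15] is a distribution on finitely many challenges. To obtain the form above, let $\mathcal B$ contain all the words they use, and let $\mathcal P$ consist of the sets passing every challenge of positive probability.

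Our letters will be coloured neighbourhoods of points in an action. Long codewords will make it costly for a pairing to do anything except join letters along the edges of an action.

### 5.1 Construction

**Views.** Put $\beta=|\mathcal B|$. Choose a power of two $\chi\ge2\beta$ with

$$\tfrac\lambda2\log\chi\ge\log\beta+K+2 .$$

A *view* is a map $z:\mathcal B\to[\chi]$ such that $\{w:z(w)=z(1)\}\in\mathcal P$. If there is no view, then $\mathsf M$ does not halt (see 5.2), and we output $\Sigma=\{(1,-1)\}$, $\theta=0$, $\eta=1$.

For a generator $a$, let $\mathcal B_a=\{w\in\mathcal B:wa\in\mathcal B\}$, and put

$${\rm out}_a(z)=(z(wa))_{w\in\mathcal B_a},\qquad{\rm in}_a(z)=(z(w))_{w\in\mathcal B_a}.$$

**Codewords.** Let $\ell$ be a large multiple of $1000$, and let $Q=2^{\ell/1000}$. A *name* is a triple $\nu=(a,v,j)$, where $a$ is a generator, $v\in[\chi]^{\mathcal B_a}$ and $j\in[Q]$.

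We assign to each name a balanced word $x(\nu)\in\{\pm1\}^\ell$ with three properties. Here $I\subseteq[\ell]$ is any set of size at least $\ell/200$.

1. Words of distinct names agree in fewer than $0.8\ell$ positions.
2. Fewer than $\ell$ names have any given restriction $x(\nu)_I$.
3. Fix $I$, an injection $\phi:I\to[\ell]$ and a sign $\epsilon$. Call $(\nu,\nu')$ a *coincidence* if $x_t(\nu)=\epsilon x_{\phi(t)}(\nu')$ for all $t\in I$, and either $\nu\ne\nu'$ or $\phi$ has no fixed point. At most $4\ell^2$ names are first members of coincidences.

To see that such words exist, choose them independently and uniformly among balanced words. For unconstrained uniform words, each of the following events has probability at most $2^{-\ell/400}$:

- a given pair of names violates property 1;
- a given name has a given restriction to $I$;
- a given pair is a coincidence.

For the last event with $\nu=\nu'$, note that the edges $\{t,\phi(t)\}$ contain a forest with at least $|I|/2$ edges.

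Conditioning on balance multiplies these probabilities by at most $(\ell+1)^2$. There are $O(2^{\ell/500})$ pairs of names. So for large $\ell$, each probability, summed over names or pairs, is at most $2^{-\ell/3000}$. In particular, property 1 holds with probability tending to one.

Events on disjoint sets of names are independent, and there are $\ell^{O(\ell)}$ choices of $I$, restriction, $\phi$ and $\epsilon$. So, except with probability $\ell^{O(\ell)}2^{-\ell^2/3000}$, property 2 holds and no $(I,\phi,\epsilon)$ has $\ell$ disjoint coincidences.

A maximal disjoint family of coincidences then covers fewer than $2\ell$ names and meets every coincidence. By property 2, each second member has fewer than $\ell$ first members. There are thus at most $2\ell+2\ell^2$ first members, which proves property 3.

By exhaustive search, find such words for some $\ell$ large enough that

$$2\beta^2\log\chi+\log(4\ell^2)\le0.1\log Q. \tag{7}$$

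**Letters.** A letter has $m=2g\ell$ cells, divided into $2g$ *slots* of length $\ell$. It is specified by a view $z$ and by indices $j_a,j'_a\in[Q]$ for each generator $a$:

- its out-slot for $a$ holds $x(a,{\rm out}_a(z),j_a)$;
- its in-slot for $a$ holds $-x(a,{\rm in}_a(z),j'_a)$.

The letter determines its view and its indices. Let $\Sigma$ be the set of all such letters, and put

$$\theta=\log(\chi Q^g)-K-1,\qquad\eta=\frac1{10m^2}.$$

### 5.2 If $\mathsf M$ halts

Take an action on $[n]$ in which every point passes. Greedy colouring gives at least $(\chi-\beta)^n\ge(\chi/2)^n$ maps $f:[n]\to[\chi]$ such that $f(wi)\ne f(i)$ whenever $w\in\mathcal B$ and $wi\ne i$.

For each such $f$, the map $z_i(w)=f(wi)$ is a view, and ${\rm out}_a(z_i)={\rm in}_a(z_{ai})$. Let $\tau$ join the out-slot for $a$ of letter $i$ to the in-slot for $a$ of letter $ai$, position by position. Each of these $gn$ pairs of slots can carry any common index. Hence

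$$|\mathcal Z(\tau)|\ge(\chi Q^g/2)^n=2^{n(\theta+K)}.$$

### 5.3 If $\mathsf M$ does not halt

Suppose $\mathbb E\,e(\sigma,\tau)\le\eta N$. Let $\mathcal E\subseteq[n]$ be the set of letters containing a cell with $\sigma_{\tau c}=\sigma_c$. Then

$$H(\mathcal E,\sigma_{\mathcal E})\le n\big(h(\eta m)+\eta m^2\big)\le n.$$

Condition on any value of $(\tau,\mathcal E,\sigma_{\mathcal E})$. It suffices to show that $\sigma$ now has entropy at most $n(\theta-1)$. Under this conditioning, $\sigma_c=-\sigma_{\tau c}$ for every cell $c$ of a letter outside $\mathcal E$.

Consider an out-slot and an in-slot for the same generator, both in letters outside $\mathcal E$. Call them *locked* if $\tau$ joins position $t$ of one to position $t$ of the other for at least $0.8\ell$ values of $t$. A slot is locked to at most one other slot, and locked slots have the same name by property 1. Let $u$ be the number of unlocked slots.

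We reveal the views first, then the locked slots, then the unlocked slots.

**Views.** For each generator $a$, the locked pairs define a partial injection $i\mapsto ai$ of $[n]$. Extend these to permutations, which gives an action of $\Gamma$.

Call $i$ *sound* if no letter $wi$ with $w\in\mathcal B$ has an unlocked slot. At most $\beta u$ points are unsound. Put $f(i)=z_i(1)$. Following the locked pairs along a reduced word $w\in\mathcal B$ shows that $z_i(w)=f(wi)$ for every sound $i$.

At least $\lambda n-\beta u$ sound points fail. For each such $i$, the map $z_i$ is nevertheless a view. So some $w\in\mathcal B$ has $wi\ne i$ and $f(wi)=f(i)$. There are at most $\beta^n$ ways to choose these words.

The resulting edges $\{i,wi\}$ form a graph with at most $n-(\lambda n-\beta u)/2$ components, and $f$ is constant on each component. The unsound views have at most $\chi^{\beta^2u}$ joint values. The views therefore have entropy at most

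$$n(\log\chi-K-2)+2\beta^2u\log\chi. \tag{8}$$

**Locked slots.** There are $gn-u/2$ locked pairs. Given the views, they contribute at most

$$(gn-u/2)\log Q. \tag{9}$$

**Unlocked slots.** Reveal these in the order of independent uniform times in $[0,1]$, as in Radhakrishnan's proof of Brégman's theorem [18]. We claim that each contributes, on average over the order, at most

$$0.4\log Q+\log(4\ell^2). \tag{10}$$

Slots in letters of $\mathcal E$ contribute nothing. For any other unlocked slot, with name $\nu$, there are three cases.

*Case 1: at least $\ell/20$ of its cells are paired within the slot.* Then $(\nu,\nu)$ is a coincidence for a fixed $(I,\phi,-1)$. So $\nu$ has at most $4\ell^2$ possible values.

*Case 2: more than $0.85\ell$ of its cells are paired into a single other slot, with name $\nu'$.* If that slot lies in a letter of $\mathcal E$, property 2 leaves fewer than $\ell$ values. Otherwise $x_t(\nu)=\epsilon x_{\phi(t)}(\nu')$ on these cells. Here $\epsilon=1$ if one slot is an in-slot and the other an out-slot, and $\epsilon=-1$ otherwise.

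- If the generators differ, then $\nu\ne\nu'$.
- If $\epsilon=-1$ and $\nu=\nu'$, then $\phi$ has no fixed point.
- If the generators agree and $\epsilon=1$, then $\phi$ has fewer than $0.8\ell$ fixed points, because the slots are not locked. Deleting them leaves more than $\ell/20$ positions.

In each situation, $(\nu,\nu')$ is a coincidence for a triple $(I,\phi,\epsilon)$ determined by $\tau$. Again $\nu$ has at most $4\ell^2$ possible values.

*Case 3: neither of the above holds.* More than $0.95\ell$ of its cells are paired into other slots, each of which receives at most $0.85\ell$ of them. These slots can be split into two groups, each receiving at least $\ell/10$ cells. (Use one slot as a group if it receives that many; otherwise fill a group greedily.)

Condition on our slot having time $t$. In each group, the fraction of partner cells already revealed has mean at least $t$. It is therefore below $1/20$ with probability at most $1.05-t$. The two groups are independent. So the probability that fewer than $\ell/200$ cells of our slot have revealed partners is at most

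$$\int_0^1(1.05-t)^2\,dt<0.4 .$$

In that event the slot contributes at most $\log Q$. Otherwise property 2 leaves fewer than $\ell$ values. This proves (10).

**Total.** Adding (8), (9) and $u$ times (10), the entropy of $\sigma$ is at most

$$n(\theta-1)+u\big[\,2\beta^2\log\chi+\log(4\ell^2)-0.1\log Q\,\big].$$

The bracket is nonpositive by (7). So $\Sigma$ is $(\theta,\eta)$-poor. This proves Proposition 4 and completes the proof of Theorem 1. ∎

## 6. Scope

The alphabets in Theorem 1 grow with $\mathsf M$ and $K$. The theorem excludes a computable formula for all finite channels of each kind. It does not exclude formulas for special classes, such as binary-input or Gaussian channels.

For state communication it gives a sharp contrast. With causal state information the tradeoff has the single-letter formula of [1]. With noncausal state information no algorithm can approximate it.

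## References

1. C. Choudhuri, Y.-H. Kim, U. Mitra, *Causal state communication*, arXiv:1203.6027.
2. J. Körner, *The concept of single-letterization in information theory*, in Open Problems in Communication and Computation, Springer, 1987.
3. A. El Gamal, Y.-H. Kim, *Network Information Theory*, Cambridge University Press, 2011.
4. C. Nair, L. Xia, M. Yazdanpanah, *Sub-optimality of Han–Kobayashi achievable region for interference channels*, ISIT 2015.
5. M. Huang, Y. Liu, Y. Liu, *Sub-optimality of Marton's inner bound for the two-receiver broadcast channel*, arXiv:2608.19869.
6. *Counterexample to a proposed capacity characterization of the relay channel*, arXiv:2609.18727.
7. D. Elkouss, D. Pérez-García, *Memory effects can make the transmission capability of a communication channel uncomputable*, Nature Communications 9 (2018).
8. C. T. Li, *Undecidability of network coding, conditional information inequalities, and conditional independence implication*, arXiv:2205.11461.
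9. M. Agarwal, *Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels*, arXiv:1804.05977.
10. C. T. Li, *First-order theory of probabilistic independence and single-letter characterizations of capacity regions*, arXiv:2108.07324.
11. R. Ahlswede, *Coloring hypergraphs: a new approach to multi-user source coding II*, J. Combin. Inform. System Sci. 5 (1980).
12. R. Eldan, *Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation*, Probab. Theory Related Fields 176 (2020).
13. A. El Alaoui, A. Montanari, *An information-theoretic view of stochastic localization*, IEEE Trans. Inform. Theory 68 (2022).
14. G. Pisier, *The Volume of Convex Bodies and Banach Space Geometry*, Cambridge University Press, 1989.
15. L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, *The Aldous–Lyons conjecture I: subgroup tests*, arXiv:2408.00110.
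16. L. Bowen, M. Chapman, T. Vidick, *The Aldous–Lyons conjecture II: undecidability*, arXiv:2501.00173.
17. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\* = RE*, arXiv:2001.04383.
18. J. Radhakrishnan, *An entropy proof of Bregman's theorem*, J. Combin. Theory Ser. A 77 (1997).
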